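\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tmix}{\tau_{\textsc{mix}}}
\newcommand{\trel}{\tau_{\textsc{rel}}}
\newcommand{\tmls}{\tau_{\textsc{mls}}}
\newcommand{\tls}{\tau_{\textsc{ls}}}
\newcommand{\am}{\kappa_{\textsc{min}}}
\newcommand{\ent}{\mathrm{Ent}}

\title{A sharp log-Sobolev inequality for the\\ colored exclusion process on any graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute, up to universal factors, the log-Sobolev constant of the colored exclusion process for every color profile and every finite weighted graph. If there are $n$ sites and the rarest color occupies $k$ of them, the inverse constant is of order $\max_{k\le s\le n/2}\log(n/s)/\Lambda(s)$, where $\Lambda$ is the spectral profile of a single random walk. This answers a question of Salez (2020), who treated the complete graph. As consequences, we describe all the ways in which the constant can depend on the colors, obtain the optimal small-set expansion constant over expanders, and determine the modified log-Sobolev constant on all graphs of bounded degree.
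\end{abstract}
\tableofcontents

\section{Introduction}

\subsection{The colored exclusion process}
Let $\kappa=(\kappa_1,\ldots,\kappa_L)$ be a list of $L\ge2$ positive integers with sum $n$, and let $\am$ be the smallest of them. The \emph{multislice} $\Omega_\kappa$ is the set of colorings $\omega\colon[n]\to[L]$ that give color $\ell$ to exactly $\kappa_\ell$ sites, for each $\ell$. We denote by $\omega^{xy}$ the result of exchanging the colors of the sites $x$ and $y$.

A \emph{weighted graph} is a symmetric array $G=(G_{xy})_{x,y\in[n]}$ of non-negative numbers, whose diagonal plays no role. Throughout the paper we fix a connected one. The \emph{$\kappa$-colored exclusion process} on $G$ is the Markov chain on $\Omega_\kappa$ that jumps from $\omega$ to $\omega^{xy}$ at rate $G_{xy}$, for each pair $x<y$. It is reversible under the uniform law. Three choices of $\kappa$ have a literature of their own:
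\begin{enumerate}[(i)]
\item $\kappa=(1,n-1)$ gives the random walk on $G$;
\item $\kappa=(k,n-k)$ gives the exclusion process with $k$ particles;
\item $\kappa=(1,\ldots,1)$ gives the interchange process.
\end{enumerate}
The first chain has $n$ states and the last has $n!$. A central problem in the area is to find out which features of these large chains can be read from the small one.

\subsection{Functional inequalities}
Write $\EE$ for the uniform average over $\Omega_\kappa$, and set $\nabla^{xy}f(\omega):=f(\omega^{xy})-f(\omega)$. The Dirichlet form and the entropy are
\[
\cE_G(f,g):=\frac12\sum_{x<y}G_{xy}\,\EE\left[\nabla^{xy}f\,\nabla^{xy}g\right],
\qquad
\ent(f):=\EE[f\log f]-\EE[f]\log\EE[f].
\]
We abbreviate $\cE_G(f,f)$ to $\cE_G(f)$. The inverse \emph{Poincar\'e}, \emph{modified log-Sobolev} and \emph{log-Sobolev} constants are the least numbers such that, for all positive $f$,
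\begin{align*}
\mathrm{Var}(f)&\le\trel(\kappa,G)\,\cE_G(f),\\
\ent(f)&\le\tmls(\kappa,G)\,\cE_G(f,\log f),\\
\ent(f)&\le\tls(\kappa,G)\,\cE_G(\sqrt f).
\end{align*}
They measure respectively the decay of variance, the decay of entropy and the hypercontractivity of the semi-group. They are ordered as follows \cite{DSC,BT}:
\begin{equation}\label{order}
2\trel(\kappa,G)\le4\tmls(\kappa,G)\le\tls(\kappa,G).
\end{equation}
We omit $\kappa$ from the notation when $\kappa=(1,n-1)$. The letter $C$ denotes a universal constant that may change from line to line, and $\lesssim$, $\asymp$ hide such constants.

Caputo, Liggett and Richthammer \cite{CLR} proved Aldous' conjecture that $\trel(\kappa,G)=\trel(G)$ for every $\kappa$. The other two constants are the subject of the following problems.

\begin{question}[Salez \cite{S}]\label{q1}
Describe $\tls(\kappa,G)$ as a function of $\kappa$.
\end{question}

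\begin{question}[Salez \cite{S}]\label{q2}
Decide whether $\tmls(\kappa,G)$ is independent of $\kappa$ up to a universal factor.
\end{question}

Our answers involve only one particle. For $v\colon[n]\to\R$, put
\[
\|v\|^2:=\sum_xv(x)^2,\qquad \cD_G(v):=\sum_{x<y}G_{xy}\,(v(x)-v(y))^2.
\]
The \emph{spectral profile} of $G$ is the non-increasing function
\[
\Lambda(s):=\min\left\{\frac{\cD_G(v)}{\|v\|^2}\colon 1\le|\mathrm{supp}\,v|\le s\right\},\qquad s=1,\ldots,\lfloor n/2\rfloor.
\]
In words, $\Lambda(s)$ is the slowest rate at which the walk can escape from a set of $s$ sites. The Poincar\'e and Cauchy--Schwarz inequalities give
\begin{equation}\label{gap}
\Lambda(s)\ge\frac{1}{2\trel(G)}.
\end{equation}

\subsection{Related works}
Question \ref{q1} is well understood in two situations. The first is the complete graph. After the work of Diaconis and Saloff-Coste \cite{DSC} and of Lee and Yau \cite{LY} on the cases (i)--(iii), the general answer was conjectured by Filmus, O'Donnell and Wu \cite{FOW} and established by Salez.

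\begin{theorem}[Complete graph, see \cite{S}]\label{th:MF}
If $G_{xy}=1/n$ for all $x\ne y$, then
\[
\log\left(\frac n\am\right)\le\tls(\kappa,G)\le\frac4{\log2}\log\left(\frac n\am\right).
\]
\end{theorem}

The second is a single particle on an arbitrary graph.

\begin{theorem}[One particle, see \cite{GMT,HPe}]\label{th:RW}
\[
\tls(G)\asymp\max_{1\le s\le n/2}\frac{\log(n/s)}{\Lambda(s)}.
\]
\end{theorem}

For two colors, the correct order is also known on cycles and lattice boxes \cite{LY,Y}, and at positive density on high-dimensional products \cite{HS}. On a general graph, the available method is comparison with the complete graph. Let $c(G)$ be the least number such that the Dirichlet form of the interchange process with rates $1/n$ is at most $c(G)$ times that with rates $G$.

\begin{theorem}[General bounds, see \cite{S}]\label{th:gen}
If $G$ is the transition matrix of simple random walk on a regular graph, then
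\[
\trel(G)+\log\left(\frac n\am\right)\lesssim\tls(\kappa,G)\lesssim c(G)\log\left(\frac n\am\right).
\]
\end{theorem}

In this setting Alon and Kozma \cite{AK} proved that $c(G)\lesssim\tmix(G)$, the mixing time of the walk, and Hermon and Salez \cite{HS} conjectured that $c(G)\asymp\trel(G)$. Hermon, Kozma and Salez \cite{HKS} recently obtained much more precise comparisons for the exclusion process, under a heat-kernel condition that rules out expanders and hypercubes; see also \cite{A}. However, no estimate of $c(G)$ can close the gap in Theorem \ref{th:gen}, because each of its two bounds has the wrong order on some graphs. Entropy constants of one particle and of permutations are compared by Bristiel and Caputo \cite{BC}, with exact results in mean-field cases.

The idea that the spectral profile should govern the exclusion process is due to Hermon and Pymar \cite{HPy}, who used it to bound mixing times. We claim no priority for the guess that a formula like the one below holds for two colors.

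\section{Results}

\subsection{Main estimate}
For an integer $1\le k\le n/2$, define
\begin{equation}\label{def:T}
T_G(k):=\max_{k\le s\le n/2}\frac{\log(n/s)}{\Lambda(s)}.
\end{equation}
This is the quantity in Theorem \ref{th:RW}, with the sets of fewer than $k$ sites left out. It provides a complete answer to Question \ref{q1}.

\begin{theorem}[The log-Sobolev constant of the colored exclusion process]\label{th:main}
For every connected weighted graph $G$ and every $\kappa$,
\[
\tls(\kappa,G)\asymp T_G(\am).
\]
\end{theorem}

The implicit constants do not depend on the number of colors, the degrees or the weights. The formula has a simple interpretation. Confining the $k=\am$ particles of the rarest color to a set of $s$ sites creates an entropy of about $k\log(n/s)$ and costs an energy of about $k\Lambda(s)$, while the exclusion rule forces $s\ge k$. The theorem says that no state, however correlated, achieves a substantially better ratio.

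Here are three examples, in which $G$ is the transition matrix of simple random walk.
\begin{itemize}
\item On expanders of any degree, $\Lambda(s)$ is of order one for all $s$, so $\tls(\kappa,G)$ is of order $\log(n/\am)$. This extension of Theorem \ref{th:MF} was anticipated in \cite{S}.
\item On tori of any dimension and on hypercubes, $\tls(G)\asymp\trel(G)$ by \cite{DSC}. Hence $\tls(\kappa,G)\asymp\trel(G)$ for every $\kappa$, and the logarithm in the upper bound of Theorem \ref{th:gen} is superfluous.
\item On the Cartesian product of a cubic expander with a clique of size $d$, the profile $\Lambda(s)$ is of order $1/d$ for $s\ge d$. For $\am\ge d$, the constant is thus of order $d\log(n/\am)$, whereas the lower bound of Theorem \ref{th:gen} is only $d+\log(n/\am)$.
\end{itemize}

\begin{remark}[Mixing times]
By \cite{DSC}, the $L^\infty$ mixing time of the process is at most $CT_G(\am)\log n$. In view of (\ref{gap}), this is $O(\trel(G)\log n)$ on every weighted graph when the densities of all colors are bounded away from zero.
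\end{remark}

\subsection{Dependence on the colors}
Theorem \ref{th:main} shows that only the rarest color matters. It also identifies exactly which functions of $\am$ can occur.

\begin{corollary}[All possible behaviors]\label{co:all}
For every $G$, the function $T_G(k)$ is non-increasing in $k$, and $T_G(k)/\log(n/k)$ is non-decreasing. Conversely, let $n=2^N$ and let $\psi\colon[N]\to(0,\infty)$ be non-decreasing, with $\psi(i)/i$ non-increasing. Then there is a weighted graph $G$ such that
\[
\tls(\kappa,G)\asymp\psi\left(\left\lfloor\log_2\frac n\am\right\rfloor\right)\qquad\text{for all }\kappa.
\]
\end{corollary}

\begin{remark}[The whole profile is needed]
The answer cannot be interpolated from the extreme cases $\am=1$ and $\am=n/2$. The choices $\psi(i)=\max\{1,i/\sqrt N\}$ and $\psi(i)=\min\{i,\sqrt N\}$ agree at both ends, but differ by a factor of order $\sqrt{\log n}$ in between.
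\end{remark}

\subsection{Small-set expansion}
Suppose that $G$ is the transition matrix of simple random walk on a $d$-regular graph. Call two colorings adjacent if they differ by an exchange along an edge, and let $\partial A$ be the resulting edge boundary of $A\subseteq\Omega_\kappa$.

\begin{corollary}[Small-set expansion over any regular graph]\label{co:sse}
For every non-empty $A\subseteq\Omega_\kappa$,
\[
\frac{|\partial A|}{|A|}\gtrsim\frac{d}{T_G(\am)}\log\left(\frac{|\Omega_\kappa|}{|A|}\right).
\]
On expanders, the best possible factor in front of the logarithm is of order $d/\log(n/\am)$.
\end{corollary}

\subsection{The modified log-Sobolev constant}
Let $p(G)$ be the ratio between the smallest positive edge weight and the largest weighted degree. For simple random walk on a $d$-regular graph, $p(G)=1/d$.

\begin{theorem}[The modified log-Sobolev constant]\label{th:mls}
For every $G$ and $\kappa$,
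\[
\frac{T_G(\am)}{\log(2/p(G))}\lesssim\tmls(\kappa,G)\lesssim T_G(\am).
\]
\end{theorem}

The two bounds match on all graphs of bounded degree. By comparison, the general relation between $\tmls$ and $\tls$ in \cite{STY}, applied to the many-particle chain, can lose a factor $\log n$. On a bounded-degree expander, $\tmls(\kappa,G)$ is of order $\log(n/\am)$. This settles Question \ref{q2}: the choice of $\kappa$ can change the modified constant by a factor of order $\log n$. By (\ref{order}) and (\ref{gap}), it can never change it by more.

For large degrees we do not determine the order of $\tmls(\kappa,G)$. Our proof suggests the following candidate.

\begin{question}
Is $\tmls(\kappa,G)$ always comparable to the inverse modified log-Sobolev constant of one particle, restricted to densities bounded by $n/\am$?
\end{question}

\section{Proofs}

\subsection{General strategy}
From now on we write
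\[
k:=\am,\qquad R:=n/k\ge2,\qquad h:=\log R,\qquad T:=T_G(k).
\]
Let $\Delta$ be the Laplacian of $G$, so that $\cD_G(v)=\langle v,\Delta v\rangle$, and let $P_t:=e^{-t\Delta}$. The notations $\cD_H$ and $\cE_H$ make sense for any weighted graph $H$, and in particular for $H=P_t$.

As in the martingale method of Lu and Yau \cite{LuY,LY}, we reveal the colors one site at a time, in a random order. Each step produces a one-particle entropy on the set $F$ of sites that are still hidden. On the complete graph, $F$ spans a smaller complete graph, which is what makes an induction possible. On a sparse graph, $F$ may span no edge at all. Two observations replace the induction.
\begin{enumerate}[(i)]
\item Particles of the same color occupy distinct sites, so the one-particle densities that arise are typically at most of order $R$. This is why sets of fewer than $k$ sites are absent from (\ref{def:T}).
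\item A random set $F$ can be equipped with a new graph on which such densities satisfy a log-Sobolev inequality. On average, the many-particle energy of this graph is almost proportional to the density of $F$, so the costs of all steps can be added up.
\end{enumerate}
The next proposition makes (ii) precise. The symbols $\bE$ and $\bP$ refer to a uniformly chosen set $F\subseteq[n]$ of size $m$, and we always write $\theta:=m/n$.

\begin{proposition}[A graph on the hidden sites]\label{pr:key}
Let $1\le m\le n$. To each set $F$ of $m$ sites one can attach a weighted graph $G^F$, with all its edges inside $F$, so that the following hold.
\begin{enumerate}[(a)]
\item If $\rho\ge R$ and $u\colon F\to\R_+$ satisfies $\sum_Fu^2=m$ and $u^2\le\rho$, then
\[
\sum_{x\in F}u(x)^2\log u(x)^2\le\frac{\log(e+\rho)}{h}\,\cD_{G^F}(u).
\]
\item For every $g\colon\Omega_\kappa\to\R$,
\[
\bE\left[\cE_{G^F}(g)\right]\le C\,\theta\log^2(e/\theta)\,T\,\cE_G(g).
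\]
\end{enumerate}
\end{proposition}

The only deep result that we use is the \emph{octopus inequality} of \cite{CLR}. It states that for any site $o$, any non-negative numbers $(a_x)_{x\ne o}$ and any $g$,
\begin{equation}\label{octopus}
\sum_{\substack{x<y\\x,y\ne o}}a_xa_y\,\EE\left[(\nabla^{xy}g)^2\right]\le\Big(\sum_{x\ne o}a_x\Big)\sum_{x\ne o}a_x\,\EE\left[(\nabla^{ox}g)^2\right].
\end{equation}
It is proved there for $\kappa=(1,\ldots,1)$, and follows for every $\kappa$ by merging colors. We need two known consequences. The first is taken from \cite{HKS}, which builds on \cite{AK,HS}. The second is the network reduction of \cite{CLR}, iterated as in \cite{Ch}. We recall the short proofs.

\begin{lemma}[Smoothing and reduction]\label{lm:oct}\
\begin{enumerate}[(a)]
\item For all $t\ge0$, we have $\cE_{P_t}\le t\,\cE_G$.
\item Let $H$ be a connected weighted graph and let $\emptyset\ne F\subseteq[n]$. There is a weighted graph $H'$ on $F$ such that $\cE_{H'}\le\cE_H$, and such that every $u\colon F\to\R_+$ has an extension $v\colon[n]\to\R_+$ with $\cD_H(v)=\cD_{H'}(u)$.
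\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Q$ be a symmetric stochastic matrix. Apply (\ref{octopus}) with $a_x=Q_{ox}$, whose sum is $1-Q_{oo}$, and move the term containing $Q_{oo}$ to the left. Summing over $o$ gives $\cE_{Q^2}\le2\cE_Q$. Iterate this $j$ times from $Q=I-t2^{-j}\Delta$, and let $j\to\infty$.

(b) To remove a site $o\notin F$, add $H_{xo}H_{oy}/\sum_{z\ne o}H_{oz}$ to the weight of each remaining pair $\{x,y\}$. The graph stays connected, and by (\ref{octopus}) the form $\cE$ does not increase. The new form $\cD$ equals the old one, evaluated at the extension whose value at $o$ is the $H_{o\cdot}$-weighted average of the other values. Repeat until only $F$ is left.
\end{proof}

The number $T$ enters the upper bound only through the following restatement of (\ref{def:T}). If $0<s\le n/2$ is a real number and $|\mathrm{supp}\,w|\le s$, then
\begin{equation}\label{FK}
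\min\{\log(n/s),h\}\,\|w\|^2\le T\,\cD_G(w).
\end{equation}
Indeed, it suffices to use $\Lambda(\max\{\lfloor s\rfloor,k\})$. If $c$ is a median of $v$, we may apply (\ref{FK}) with $s=n/2$ to both $(v-c)_+$ and $(v-c)_-$. Their energies add up to at most $\cD_G(v)$, so
\begin{equation}\label{median}
\|v-c\|^2\le\frac{T}{\log2}\,\cD_G(v),\qquad\text{and hence}\qquad\trel(G)\le\frac T{\log 2}.
\end{equation}

\subsection{Sampling a random set of sites}
We first estimate how fast one particle spreads.

\begin{lemma}[Heat-kernel estimate]\label{lm:heat}
Let $0<\eta\le1$ and $t\ge\frac{4T}{h}\log^2(e/\eta)$. Then for every site $x$,
\[
\left\|P_t(x,\cdot)-\tfrac1n\right\|^2\le\eta.
\]
\end{lemma}

\begin{proof}
If $\log(e/\eta)\ge h/4$, then $t\ge T\log(e/\eta)$. The left-hand side is at most $e^{-2t/\trel(G)}$, which is at most $\eta$ by (\ref{median}).

Otherwise $e\le e/\eta<R^{1/4}$. The number $s:=4/\eta$ is then less than $\sqrt R$, so that $n/s\ge\sqrt R\ge2$. Since $v_t:=P_t(x,\cdot)$ is a probability vector, $(v_t-1/s)_+$ is supported on at most $s$ sites. By (\ref{FK}),
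\[
\|v_t\|^2\le\left\|(v_t-1/s)_+\right\|^2+\frac2s\le\frac{2T}{h}\cD_G(v_t)+\frac\eta2.
\]
This holds at all times, and $\frac{d}{dt}\|v_t\|^2=-2\cD_G(v_t)$. Therefore $\|v_t\|^2\le e^{-ht/T}+\eta/2$, which is at most $\eta$ for the given $t$. Subtracting the mean only decreases the norm.
\end{proof}

A typical random set $F$ may contain many more than its share of the sites in some regions, so we cannot hope that $\sum_F\phi^2\lesssim\theta\|\phi\|^2$ for all $\phi$. The next lemma, which is the heart of the proof, shows that the failure is controlled by a Dirichlet form of small average cost.

\begin{lemma}[Sampling inequality]\label{lm:sample}
To each set $F$ of $m$ sites one can attach a weighted graph $W=W(F)$ on $[n]$ such that
\begin{equation}\label{sample1}
\sum_{x\in F}\phi(x)^2\le10\,\theta\,\|\phi\|^2+\cD_W(\phi)\qquad\text{for all }\phi\colon[n]\to\R,
\end{equation}
and
\begin{equation}\label{sample2}
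\bE\left[\cE_W(g)\right]\le C\,\theta\log^2(e/\theta)\,\frac Th\,\cE_G(g)\qquad\text{for all }g\colon\Omega_\kappa\to\R.
\end{equation}
\end{lemma}

\begin{proof}
We let the indicator of $F$ flow to its mean $\theta$, and pay for the flow one time interval after another. For $j\ge0$, set
\[
t_j:=\frac{4T}h\log^2\left(\frac{e\,4^j}{\theta}\right),\qquad Q_j:=P_{t_{j+1}-t_j},\qquad\zeta_j:=P_{t_j}\mathbf 1_F-\theta.
\]
Then $\zeta_{j+1}=Q_j\zeta_j$ and $\zeta_j\to0$. The variance formula for sampling without replacement and Lemma \ref{lm:heat} give
\begin{equation}\label{var}
\bE\left[\zeta_j(x)^2\right]=\theta\,\frac{n-m}{n-1}\left\|P_{t_j}(x,\cdot)-\tfrac1n\right\|^2\le\theta^2\,4^{-j}.
\end{equation}
Write $\delta_{xy}:=\phi(x)-\phi(y)$. Averaging $\phi(x)^2\le2\delta_{xy}^2+2\phi(y)^2$ over $y$ with the weights $P_{t_0}(x,y)$, and summing over $x\in F$, we get
\begin{equation}\label{first}
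\sum_{x\in F}\phi(x)^2\le2\sum_{x\in F}\sum_yP_{t_0}(x,y)\,\delta_{xy}^2+2\theta\|\phi\|^2+2\langle\zeta_0,\phi^2\rangle.
\end{equation}
The last term telescopes. Since $Q_j$ is symmetric and stochastic,
\begin{align*}
2\langle\zeta_0,\phi^2\rangle&=2\sum_{j\ge0}\langle\zeta_j,\phi^2-Q_j\phi^2\rangle\\
&=\sum_{j\ge0}\sum_{x,y}Q_j(x,y)\;2\,\zeta_j(x)\,\delta_{xy}\,(\phi(x)+\phi(y))\\
&\le\sum_{j\ge0}\sum_{x,y}Q_j(x,y)\left[\frac{2^j}\theta\,\zeta_j(x)^2\,\delta_{xy}^2+\frac\theta{2^j}\,(\phi(x)+\phi(y))^2\right]\\
&\le\sum_{j\ge0}\sum_{x,y}\frac{2^j}\theta\,\zeta_j(x)^2\,Q_j(x,y)\,\delta_{xy}^2+8\theta\|\phi\|^2.
\end{align*}
Together with (\ref{first}), this proves (\ref{sample1}) for $W_{xy}:=U_{xy}+U_{yx}$, where
\[
U_{xy}:=2\,\mathbf 1_F(x)P_{t_0}(x,y)+\sum_{j\ge0}\frac{2^j}\theta\,\zeta_j(x)^2\,Q_j(x,y).
\]
By (\ref{var}), we have $\bE[U]\le2\theta P_{t_0}+\theta\sum_j2^{-j}Q_j$ entry-wise. In particular, $U$ is finite for every $F$. Lemma \ref{lm:oct}(a) now yields
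\[
\bE\left[\cE_W(g)\right]\le2\theta\Big(2t_0+\sum_{j\ge0}2^{-j}t_{j+1}\Big)\cE_G(g).
\]
Since $t_j\le C(j+1)^2\log^2(e/\theta)\,T/h$, this is (\ref{sample2}).
\end{proof}

\subsection{One particle with a bounded density}
We will apply the sampling inequality to a function whose square behaves like an entropy density. For $A>0$ and $\rho\ge R$, define
\[
\Psi(t):=|t|\,\sqrt{\log\left(e+\min\{t^2/A,\rho\}\right)},\qquad t\in\R.
\]
Differentiating shows that
\begin{equation}\label{lip}
|\Psi(t)-\Psi(t')|\le2\sqrt{\log(e+\rho)}\;|t-t'|.
\end{equation}
The following estimate on the whole graph comes from the classical truncation method; see \cite{BCLS,GMT}.

\begin{lemma}[Capped log-Sobolev inequality]\label{lm:cap}
Let $v\colon[n]\to\R$ be non-constant, let $c$ be a median of $v$, and take $A:=\|v-c\|^2/n$. Then
\[
\|\Psi(v-c)\|^2\le C\log(e+\rho)\,\frac Th\,\cD_G(v).
\]
\end{lemma}

\begin{proof}
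Let $w:=|v-c|$, so that $\cD_G(w)\le\cD_G(v)$. For $j\ge1$, set
\[
a_j:=2^j\sqrt A,\qquad w_j:=\min\{(w-a_j)_+,a_j\}.
\]
The intervals $(a_j,2a_j)$ are disjoint, hence $\sum_j\cD_G(w_j)\le\cD_G(w)$. By Markov's inequality, $w_j$ is supported on at most $4^{-j}n$ sites. Applying (\ref{FK}) to each $w_j$ and summing, we find
\begin{equation}\label{levels}
\sum_{j\ge1}\min\{j,h\}\,a_j^2\,\big|\{w\ge2a_j\}\big|\le T\,\cD_G(v).
\end{equation}
At a site where $2a_j\le w<4a_j$, we have
\[
\Psi(w)^2\le16\,a_j^2\min\left\{\log(e+4^{j+2}),\log(e+\rho)\right\}\le C\,\frac{\log(e+\rho)}h\,\min\{j,h\}\,a_j^2,
\]
because $\log(e+\rho)\ge h$. Such sites are thus handled by (\ref{levels}). At all other sites $w<4\sqrt A$, so $\Psi(w)^2\le3w^2$, and we use (\ref{median}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:key}]
Take $W$ from Lemma \ref{lm:sample} and consider the connected weighted graph
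\[
H:=h\,W+\theta\,T\,G.
\]
We claim that if $u$ is as in (a), then every extension $v\colon[n]\to\R_+$ of $u$ satisfies
\begin{equation}\label{claim}
\sum_Fu^2\log u^2\le C_0\,\frac{\log(e+\rho)}h\,\cD_H(v),
\end{equation}
with $C_0$ universal. Granting this, let $H'$ be the reduction of $H$ to $F$ provided by Lemma \ref{lm:oct}(b), and put $G^F:=C_0H'$. Then (a) follows from (\ref{claim}), and (b) follows from $\cE_{H'}\le\cE_H$ and (\ref{sample2}).

To prove (\ref{claim}), we may assume that $v$ is not constant. Let $c$ and $A$ be as in Lemma \ref{lm:cap}, and set $\phi:=\Psi(v-c)$. On $F$, define $V:=\log(e+u^2)$. Then
\[
1\le V\le\log(e+\rho),\qquad\sum_Fe^V=(e+1)m,\qquad\sum_FV\le(e+1)m.
\]
Considering $t$ near $0$, $1$ and $\infty$, one checks that $t^2\log t^2-t^2+1\le C(t-1)^2\log(e+t^2)$ for all $t\ge0$. Moreover $c\ge0$ and $\sum_Fu^2=m$, so the triangle inequality in $\ell^2(F)$ gives $m(c-1)^2\le\sum_F(u-c)^2$. Consequently,
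\begin{equation}\label{center}
\sum_Fu^2\log u^2\le C\sum_FV\,(u-1)^2\le C\sum_FV\,(u-c)^2.
\end{equation}
Next, for every $z\ge0$,
\[
Vz\le z\log\left(e+\min\{z,\rho\}\right)+e^V.
\]
For $z\ge\rho$ this follows from $V\le\log(e+\rho)$, and for $z<\rho$ from Young's inequality $Vz\le z\log z+e^{V-1}$. We take $z=(u-c)^2/A$, multiply by $A$ and sum over $F$. As $Am=\theta\|v-c\|^2\le\theta\|\phi\|^2$, we obtain
\[
\sum_FV\,(u-c)^2\le\sum_F\phi^2+(e+1)\,\theta\|\phi\|^2\le14\,\theta\|\phi\|^2+\cD_W(\phi),
\]
where the second step is (\ref{sample1}). Lemma \ref{lm:cap} bounds $\|\phi\|^2$, and (\ref{lip}) gives $\cD_W(\phi)\le4\log(e+\rho)\,\cD_W(v)$. Inserting both estimates into (\ref{center}) proves (\ref{claim}).
\end{proof}

\subsection{Putting things together}
\begin{proof}[Proof of the upper bounds in Theorems \ref{th:main} and \ref{th:mls}]
By (\ref{order}), it is enough to show that $\tls(\kappa,G)\le CT$. Fix $f>0$ with $\EE[f]=1$. We write $\EE_F$ and $\ent_F$ for the expectation and the entropy conditionally on the colors outside $F$.

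Reveal the sites in a uniformly random order, independent of $\omega$. When $m$ sites remain hidden, they form a uniform set $F$, and the next site is uniform in $F$. Averaging the chain rule for entropy over the order, we get
\begin{equation}\label{chain}
\ent(f)=\sum_{m=1}^n\bE\,\EE[J_F],\qquad J_F:=\frac1m\sum_{x\in F}\ent_F\big(\EE_F[f\,|\,\omega_x]\big).
\end{equation}
Let $N_\ell$ be the number of sites of color $\ell$ in $F$. It is determined by the colors outside $F$, and given those, the coloring of $F$ is uniform among those with these counts. For each $\ell$ with $N_\ell\ge1$, define $u_\ell\colon F\to\R_+$ by
\[
u_\ell(x)^2:=\frac{\EE_F[f\,|\,\omega_x=\ell]}{\EE_F[f]}=\frac m{N_\ell}\,\frac{\EE_F[f\,\mathbf 1_{\omega_x=\ell}]}{\EE_F[f]}.
\]
Then
\begin{equation}\label{J}
\sum_Fu_\ell^2=m,\qquad u_\ell^2\le\frac m{N_\ell},\qquad J_F=\frac{\EE_F[f]}m\sum_{\ell\colon N_\ell\ge1}\frac{N_\ell}m\sum_Fu_\ell^2\log u_\ell^2.
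\end{equation}
Fix a universal $n_0\ge1$ such that $2n^2\exp(-n^{1/4}/8)\le1$ whenever $n>n_0$, and choose the cap
\[
\rho:=n_0\,R^2\,\theta^{-4},\qquad\text{so that}\qquad\frac{\log(e+\rho)}{h}\le C\log(e/\theta).
\]
Let $B_F$ be the event that $1\le N_\ell<m/\rho$ for some color $\ell$.

\medskip\noindent\emph{Outside $B_F$.}
Proposition \ref{pr:key}(a) applies to every $u_\ell$. For $x,y\in F$, the map $\omega\mapsto\omega^{xy}$ preserves the conditional law and sends $\{\omega_x=\ell\}$ onto $\{\omega_y=\ell\}$. The triangle inequality in $L^2$ therefore gives
\[
\EE_F[f]\,\big(u_\ell(x)-u_\ell(y)\big)^2\le\EE_F\left[\big(\nabla^{xy}\sqrt f\big)^2\,\Big|\,\omega_x=\ell\right].
\]
Averaging over $\ell$ with the weights $N_\ell/m$ removes the conditioning on $\omega_x$. By (\ref{J}),
\[
J_F\,\mathbf 1_{B_F^c}\le\frac{C\log(e/\theta)}m\sum_{x<y}G^F_{xy}\;\EE_F\left[\big(\nabla^{xy}\sqrt f\big)^2\right].
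\]
The graph $G^F$ does not depend on $\omega$. We may thus take expectations and use Proposition \ref{pr:key}(b), which yields
\begin{equation}\label{good}
\bE\,\EE\left[J_F\,\mathbf 1_{B_F^c}\right]\le\frac Cn\,\log^3\left(\frac{en}m\right)T\,\cE_G(\sqrt f).
\end{equation}

\noindent\emph{On $B_F$.}
We first check that $\bP(\omega\in B_F)\le1/(2n)$ for every fixed $\omega$. If $\rho\ge n$, then $B_F$ is empty. If not, then $n>n_0$, $R<n^{1/2}$ and $\theta>n^{-1/4}$, so that $\theta k>n^{1/4}$. Under $\bP$, the count $N_\ell$ is hypergeometric with mean $\theta\kappa_\ell\ge\theta k$, while $m/\rho\le m/(2R)=\theta k/2$. The Chernoff bound, which is valid without replacement \cite{H}, gives
\[
\bP(\omega\in B_F)\le L\,e^{-\theta k/8}\le\frac1{2n}.
\]
Now $J_F\le\ent_F(f)\le\EE_F[f\log f-f+1]$, and the function $f\log f-f+1$ is non-negative with mean $\ent(f)$. Since $B_F$ is determined by the colors outside $F$,
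\begin{equation}\label{bad}
\bE\,\EE\left[J_F\,\mathbf 1_{B_F}\right]\le\EE\big[(f\log f-f+1)\,\bP(\omega\in B_F)\big]\le\frac{\ent(f)}{2n}.
\end{equation}

Finally, insert (\ref{good}) and (\ref{bad}) into (\ref{chain}):
\[
\ent(f)\le\frac12\ent(f)+C\,T\,\cE_G(\sqrt f)\int_0^1\log^3(e/\theta)\,d\theta.
\]
The integral is finite, and the upper bounds follow.
\end{proof}

\subsection{Lower bounds}
Fix an integer $s$ with $k\le s\le n/2$, and write $p=p(G)$. A minimizer in the definition of $\Lambda(s)$ may be too concentrated to accommodate many particles, so we first flatten it.

\begin{lemma}[A flat test function]\label{lm:flat}
There are a function $v\colon[n]\to[0,1]$ and a non-empty set $S$ such that $v\ge1/2$ on $S$,
\[
\|v\|^2\le\min\{s,32|S|\},\qquad\cD_G(v)\le32\,\Lambda(s)\,|S|,
\]
and $v(x)\ge\frac p2\,v(y)$ whenever $G_{xy}>0$.
\end{lemma}

\begin{proof}
Let $\varphi\ge0$ achieve $\Lambda(s)$. For $i\in\mathbb Z$, set $w_i:=\min\{(2^{-i}\varphi-1)_+,1\}$ and $S_i:=\{w_i=1\}$. The $w_i$ are non-negative, non-decreasing functions of $\varphi$, and $\varphi=\sum_i2^iw_i$. Therefore
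\[
\sum_i4^i\left(\|w_i\|^2+\frac{\cD_G(w_i)}{\Lambda(s)}\right)\le2\|\varphi\|^2\le32\sum_i4^i|S_i|.
\]
The last step holds because a site where $2^{i+1}\le\varphi<2^{i+2}$ belongs to $S_i$. Hence there is an $i$ for which $S:=S_i$ is non-empty and $\|w_i\|^2+\cD_G(w_i)/\Lambda(s)\le32|S|$. Also $\|w_i\|^2\le s$.

Let $D$ be the largest weighted degree and let $Q:=I-\Delta/D$, a symmetric stochastic matrix. Define
\[
v:=(I+\Delta/D)^{-1}w_i=\sum_{j\ge0}2^{-j-1}Q^jw_i.
\]
The first expression shows that $\|v\|\le\|w_i\|$ and $\cD_G(v)\le\cD_G(w_i)$. The second shows that $w_i/2\le v\le1$ and $v\ge Qv/2$. All the claims follow.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{th:main} and \ref{th:mls}]
Put $r:=n/s\le R$. We must show that
\begin{equation}\label{goal}
\frac{\log r}{\Lambda(s)}\lesssim\min\big\{\tls(\kappa,G),\ \log(2/p)\,\tmls(\kappa,G)\big\}.
\end{equation}
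When $r$ is bounded, this follows from (\ref{order}), (\ref{gap}) and $\trel(\kappa,G)=\trel(G)$. So we assume that $r$ exceeds a large universal constant.

Let $\xi$ be the set of sites occupied by a fixed color of size $k$. It is a uniform $k$-subset of $[n]$. With $v$ and $S$ as in Lemma \ref{lm:flat}, define
\[
b:=1+r\,v^2,\qquad f:=\frac1Z\prod_{x\in\xi}b(x),
\]
where $Z$ is chosen so that $\EE[f]=1$. Note that $1\le b\le2R$ and $\sum_xb(x)\le2n$.

We denote by $e_j(X)$ the elementary symmetric polynomial of degree $j$ in the numbers $(b(x))_{x\in X}$. Expanding $k\,e_k(X)$ over the pairs formed by a $(k-1)$-subset and one more element, we see that
\begin{equation}\label{sym}
(|X|-k+1)\,e_{k-1}(X)\le k\,e_k(X)\le2n\,e_{k-1}(X).
\end{equation}

\noindent\emph{Energy.}
An exchange affects $f$ only if exactly one of its two sites lies in $\xi$. Hence
\[
\cE_G(\sqrt f)=\sum_{x<y}G_{xy}\,\frac{e_{k-1}([n]\setminus\{x,y\})}{e_k([n])}\left(\sqrt{b(x)}-\sqrt{b(y)}\right)^2.
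\]
By (\ref{sym}), the fraction is at most $k/(n-k+1)\le2k/n$. The map $t\mapsto\sqrt{1+rt^2}$ is $\sqrt r$-Lipschitz, so
\begin{equation}\label{energy}
\cE_G(\sqrt f)\le\frac{2kr}n\,\cD_G(v)\le64\,\frac{kr|S|}n\,\Lambda(s).
\end{equation}
Moreover, a transition multiplies $f$ by a factor between $p^2/4$ and $4/p^2$. Since $(q-1)\log q\le(4+\log q)(\sqrt q-1)^2$ for $q\ge1$, we also have
\begin{equation}\label{production}
\cE_G(f,\log f)\le C\log(2/p)\,\cE_G(\sqrt f).
\end{equation}

\noindent\emph{Entropy.}
Let $\nu_x:=\EE[f\,\mathbf 1_{x\in\xi}]$. By (\ref{sym}),
\[
\frac{\nu_x}{1-\nu_x}=b(x)\,\frac{e_{k-1}([n]\setminus\{x\})}{e_k([n]\setminus\{x\})}\ge\frac{k\,b(x)}{2n}.
\]
The right-hand side is at most $1$, so $\nu_x\ge k\,b(x)/(4n)$. Maclaurin's inequality gives $Z\le(1+r\|v\|^2/n)^k$. As $b\ge r/4$ on $S$, we conclude that
\begin{equation}\label{entropy}
\ent(f)=\sum_x\nu_x\log b(x)-\log Z\ge\frac{kr|S|}n\left(\frac{\log(r/4)}{16}-32\right).
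\end{equation}
For large $r$, the estimates (\ref{energy}), (\ref{production}) and (\ref{entropy}) imply (\ref{goal}). It remains to maximize over $s$.
\end{proof}

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{co:all}]
Because $\Lambda$ is non-increasing,
\[
T_G(k)=\max_{1\le s\le n/2}\frac{\min\{\log(n/s),\log(n/k)\}}{\Lambda(s)},
\]
and both monotonicity properties can be read from this formula.

For the converse, set $\Gamma(0):=0$ and $\Gamma(i):=i/\psi(i)$, a non-decreasing sequence. Let $\Pi_j$ be the operator that averages a function over each dyadic block of $2^{1-j}n$ sites. We take for $G$ the connected weighted graph with Laplacian
\[
\Delta=\sum_{j=1}^N\big(\Gamma(j)-\Gamma(j-1)\big)(I-\Pi_j).
\]
If $|\mathrm{supp}\,v|\le2^{-i}n$, the Cauchy--Schwarz inequality gives $\|\Pi_jv\|^2\le\|v\|^2/2$ for all $j\le i$. Hence $\Lambda(2^{-i}n)\ge\Gamma(i)/2$. The indicator of a dyadic block of $2^{-i}n$ sites is fixed by $\Pi_j$ for all $j>i$, so $\Lambda(2^{-i}n)\le\Gamma(i)$. It follows that
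\[
T_G(k)\asymp\max_{1\le i\le\log_2(n/k)}\frac i{\Gamma(i)}=\psi\left(\left\lfloor\log_2\frac nk\right\rfloor\right),
\]
and Theorem \ref{th:main} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:sse}]
By continuity, the log-Sobolev inequality of Theorem \ref{th:main} applies to $f=\mathbf 1_A$, for which
\[
\cE_G(\sqrt f)=\frac{|\partial A|}{d\,|\Omega_\kappa|},\qquad\ent(f)=\frac{|A|}{|\Omega_\kappa|}\log\left(\frac{|\Omega_\kappa|}{|A|}\right).
\]
This gives the first claim. On expanders, $T_G(k)$ is of order $\log(n/k)$. To see that the resulting factor is optimal, we use the same set as in \cite{S}: let $A$ be the event that a color of size $k$ occupies $k$ prescribed sites. Then $|\partial A|\le dk|A|$, and $|\Omega_\kappa|/|A|=\binom nk\ge(n/k)^k$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} G.~Alon. Spectral comparison on Specht modules and mixing of the interchange process. arXiv:2610.22151, 2026.
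\bibitem{AK} G.~Alon and G.~Kozma. Comparing with octopi. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2020.
\bibitem{BCLS} D.~Bakry, T.~Coulhon, M.~Ledoux and L.~Saloff-Coste. Sobolev inequalities in disguise. \emph{Indiana Univ. Math. J.} 44, 1995.
\bibitem{BT} S.~G. Bobkov and P.~Tetali. Modified logarithmic Sobolev inequalities in discrete settings. \emph{J. Theoret. Probab.} 19, 2006.
\bibitem{BC} A.~Bristiel and P.~Caputo. Entropy inequalities for random walks and permutations. arXiv:2109.06009, 2021.
\bibitem{CLR} P.~Caputo, T.~M. Liggett and T.~Richthammer. Proof of Aldous' spectral gap conjecture. \emph{J. Amer. Math. Soc.} 23, 2010.
\bibitem{Ch} J.~P. Chen. The moving particle lemma for the exclusion process on a weighted graph. \emph{Electron. Commun. Probab.} 22, 2017.
\bibitem{DSC} P.~Diaconis and L.~Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. \emph{Ann. Appl. Probab.} 6, 1996.
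\bibitem{FOW} Y.~Filmus, R.~O'Donnell and X.~Wu. A log-Sobolev inequality for the multislice, with applications. arXiv:1809.03546, 2018.
\bibitem{GMT} S.~Goel, R.~Montenegro and P.~Tetali. Mixing time bounds via the spectral profile. \emph{Electron. J. Probab.} 11, 2006.
\bibitem{HKS} J.~Hermon, G.~Kozma and J.~Salez. Universality of cutoff for the Exclusion Process. arXiv:2609.31187, 2026.
\bibitem{HPe} J.~Hermon and Y.~Peres. A characterization of $L_2$ mixing and hypercontractivity via hitting times and maximal inequalities. \emph{Probab. Theory Related Fields} 170, 2018.
\bibitem{HPy} J.~Hermon and R.~Pymar. The exclusion process mixes (almost) faster than independent particles. \emph{Ann. Probab.} 48, 2020.
\bibitem{HS} J.~Hermon and J.~Salez. The interchange process on high-dimensional products. \emph{Ann. Appl. Probab.} 31, 2021.
\bibitem{H} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58, 1963.
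\bibitem{LY} T.-Y. Lee and H.-T. Yau. Logarithmic Sobolev inequality for some models of random walks. \emph{Ann. Probab.} 26, 1998.
\bibitem{LuY} S.~L. Lu and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \emph{Comm. Math. Phys.} 156, 1993.
\bibitem{S} J.~Salez. A sharp log-Sobolev inequality for the multislice. arXiv:2004.05833, 2020.
\bibitem{STY} J.~Salez, K.~Tikhomirov and P.~Youssef. Upgrading MLSI to LSI for reversible Markov chains. \emph{J. Funct. Anal.} 285, 2023.
\bibitem{Y} H.-T. Yau. Logarithmic Sobolev inequality for generalized simple exclusion processes. \emph{Probab. Theory Related Fields} 109, 1997.
\end{thebibliography}
\end{document}
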